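\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BO}{\mathcal{O}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\BA}{\mathbf{BA}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ht}{\operatorname{H}}
\newcommand{\x}{\mathbf{x}}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}

\begin{document}

\title[Badly approximable $S$-numbers and non-homogeneous minimal sets]{Badly approximable $S$-numbers\\ and non-homogeneous minimal sets}
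\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For infinitely many totally complex quartic fields $K$ we construct a compact minimal set of the maximal split torus acting on $\SL_2(K_S)/\SL_2(\BO)$ which lies in no closed orbit of a proper connected subgroup containing the torus. This disproves, on these spaces, the conjectures of Margulis and Katok--Spatzier on orbit closures and invariant measures. It also gives uncountably many transcendental $S$-numbers which are badly approximable uniformly in all weights. The construction uses a subdivision rule for discrete conformal maps.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Badly approximable real numbers correspond to bounded geodesic rays on the modular surface, and there are many more of them than the quadratic irrationals which come from closed geodesics. In higher rank the opposite is expected. Cassels and Swinnerton-Dyer~\cite{CSD} suggested that a product of three real linear forms which stays away from zero on $\Z^3\smallsetminus\{0\}$ must come from a cubic field, and they showed that this would imply Littlewood's conjecture.

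Both phenomena can be studied over a number field $K$. Write $\BO$ for its ring of integers, $S$ for its set of Archimedean places, and $\iota_S$ for its embedding into $K_S=\prod_{v\in S}K_v$. Put
\[
G=\SL_2(K_S),\qquad \Gamma=\iota_S(\SL_2(\BO)),\qquad X_K=G/\Gamma .
\]
Let $T\subset G$ be the diagonal subgroup, and let $A\cong\R^{S}$ consist of the elements
\[
a_{\mathbf t}=\big(\diag(e^{t_v},e^{-t_v})\big)_{v\in S}.
\]
An \emph{$S$-number} $\x\in K_S$ gives the point $\Lambda_\x=\left(\begin{smallmatrix}1&\x\\0&1\end{smallmatrix}\right)\Gamma$. It belongs to the set $\BA_K$ of badly approximable $S$-numbers exactly when $a_{\mathbf t}\Lambda_\x$ stays bounded along the ray on which all $t_v$ are equal and positive~\cite{EGL}. Other rays in $\R_{\ge0}^S$ correspond to approximation with weights.

Along one ray there is an abundance of bounded trajectories. Kleinbock and Ly~\cite{KL} proved that $\BA_K$ is winning for an absolute Schmidt game, and the bounded orbits of any one-parameter subgroup of $A$ form a hyperplane absolute winning set~\cite{AGGL}; see~\cite{Wu} for general homogeneous spaces. These results handle countably many weights at a time. Here we ask about all weights at once. Call $\x$ \emph{totally badly approximable} if
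\[
\{a_{\mathbf t}\Lambda_\x : t_v\ge0\text{ for all }v\in S\}\quad\text{is bounded in }X_K .
\]
There are two algebraic sources of such numbers, cf.~\cite{Hines}. Quadratic irrationals over $K$ come from compact $T$-orbits. If $K$ is a CM field, the zeros of anisotropic Hermitian forms come from compact orbits of a product of copies of $\SL_2(\R)$. When $\#S\ge2$, the following conjecture predicts that all compact minimal sets are of such an algebraic nature.

A closed set is \emph{homogeneous} if it is an orbit of a closed subgroup of $G$, and a measure is homogeneous if it is the invariant measure on a closed orbit. A point $y$ has a \emph{rank one factor} if there are a closed connected subgroup $F\supseteq A$ with $Fy$ closed, and a continuous epimorphism from $F$ to a Lie group which maps the stabilizer of $y$ to a closed subgroup and $A$ to a non-trivial one-parameter subgroup.

\begin{Conj}[Margulis~\cite{Margulis}; see also Katok--Spatzier~\cite{KS}]\label{Conj}
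\mbox{}
\begin{itemize}
\item[(a)] If $y$ has no rank one factor, then $\overline{Ay}$ is homogeneous.
\item[(b)] An $A$-invariant ergodic probability measure whose support contains no point with a rank one factor is homogeneous.
\end{itemize}
\end{Conj}

The conjecture was made for general homogeneous spaces. The main evidence for it is the classification of measures of positive entropy~\cite{EKL}. Unbounded counterexamples to (a) were found by Maucourant~\cite{Maucourant}, Shapira~\cite{Shapira} and, on the spaces $X_K$, Tomanov~\cite{Tomanov}. Bounded ones appeared very recently:

\begin{Thm}[{\cite[Theorem A]{WW}}]
For $m\ge2$, the Cartan subgroup has a bounded orbit in $\Sp_{2m}(\R)/\Sp_{2m}(\Z)$ whose closure, with the orbit removed, is not covered by countably many orbits of proper closed subgroups.
\end{Thm}

These results do not provide a non-homogeneous compact \emph{minimal} set or a non-homogeneous ergodic \emph{measure}. We construct both. Call a quartic field $K$ \emph{admissible} if it contains $\sqrt{-2}$ or $\sqrt{-3}$ and has a unit $t$ of infinite order such that
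\begin{equation}\label{eq:adm}
t\equiv1 \pmod{2\BO}\qquad\text{and}\qquad 1-t^2\text{ is a sum of two squares in }K .
\end{equation}
For such $K$ we have $G=\SL_2(\C)\times\SL_2(\C)$ and $A\cong\R^2$. In Appendix~\ref{App} we show that infinitely many admissible fields are not CM; one of them is $\Q\big(\sqrt{-27+16\sqrt{-2}}\big)$. The cyclotomic fields $\Q(\zeta_8)$ and $\Q(\zeta_{12})$ are admissible too.

Our main result is the following.

\begin{Thm}\label{Thm:Main}
Let $K$ be admissible. Then some compact subset of $X_K$ contains infinitely many compact $T$-orbits, as well as a non-empty compact $A$-minimal set $Y$ such that:
\begin{itemize}
\item[\rm(i)] $Y$ is not homogeneous;
\item[\rm(ii)] if $K$ is not a CM field, then $G$ is the only closed connected subgroup which contains $A$ and has a closed orbit meeting $Y$.
\end{itemize}
\end{Thm}

\begin{Cor}\label{Cor:Measure}
Both parts of Conjecture~\ref{Conj} fail on $X_K$ for infinitely many quartic fields $K$. The orbit in {\rm(a)} can be taken bounded, with minimal closure, and the measure in {\rm(b)} compactly supported.
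\end{Cor}

The construction also has a Diophantine consequence. Put $\Ht(\x)=\prod_{v\in S}|x_v|^{[K_v:\R]}$, and let $N$ be the norm from $K$ to $\Q$.

\begin{Cor}\label{Cor:Numbers}
Let $K$ be admissible. There are uncountably many totally badly approximable $\x\in K_S$ with both coordinates transcendental. For each of those we construct there is $c>0$ such that
\begin{equation}\label{eq:total}
\Ht\big(\x+\iota_S(p/q)\big)\ge \frac{c}{|N(q)|^{2}}
\end{equation}
for all $p,q\in\BO$ with $q\neq0$ and $\max_v|x_v+\iota_v(p/q)|\le1$.
\end{Cor}

The method is confined to these quartic fields. It says nothing about totally real fields, about the original question of~\cite{CSD}, or about Littlewood's conjecture.

The idea is to tile a flat by finitely many commuting squares of matrices. The squares come from Hirota's equation~\cite{Hirota}, or equivalently from the discrete conformal maps of Bobenko and Pinkall~\cite{BP}. The matrices are the standard Lax pair of this equation~\cite{NC,BS}, with the spectral parameter specialized by means of the unit $t$. What makes the tiling aperiodic is a subdivision rule, which acts on the shapes of the squares through the rotation group of the octahedron and therefore produces only finitely many shapes.

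This rule comes from the substitution $t\mapsto t^2$. It was suggested by the paperfolding counterexamples to the $t$-adic Littlewood conjecture over finite fields, due to Adiceam, Nesharim and Lunnon~\cite{ANL} and to Lai and Sprang~\cite{LS}. A related phenomenon is Bacher's evaluation~\cite{Bacher} of the Hankel determinants of $\prod_n(1+it^{2^n})$. Over function fields, bounded non-closed diagonal orbits were found by Huang and Shi~\cite{HS}, and flats in products of trees which carry substitution tilings were found by Caprace and Vast~\cite{CV}.

The subdivision rule is given in \S\ref{Sec:Nets}. In \S\ref{Sec:Orbits} we turn solutions of Hirota's equation into bounded orbits. Theorem~\ref{Thm:Main} and the corollaries are proved in \S\ref{Sec:Proof}, and Appendix~\ref{App} supplies the admissible fields.

\section{Nets and their subdivision}\label{Sec:Nets}

\subsection{The octahedron}
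Let $k$ be $\Q(\sqrt{-2})$ or $\Q(\sqrt{-3})$, and let $E=k(i)\subset\C$. We denote by $z\mapsto z^\tau$ the non-trivial automorphism of $E/k$ and put $\Nm(z)=zz^\tau$. Note that $\tau$ is not complex conjugation: it changes the sign of $i$ and also that of $\sqrt2$, respectively $\sqrt3$.

Consider the M\"obius map
\[
f(u)=\frac{u-i}{1-iu}.
\]
For $j=\pm i$ it satisfies
\begin{equation}\label{eq:f}
f(f(u))=\frac1u,\qquad f\Big(\frac1u\Big)=\frac1{f(u)},\qquad f(-u)=-\frac1{f(u)},\qquad f\big(jf(u)\big)=jf(ju).
\end{equation}
In the last identity both sides equal $\frac{1-u}{1+u}$ if $j=i$, and $\frac{u+1}{u-1}$ if $j=-i$.

On the Riemann sphere, the maps $f$, $u\mapsto iu$ and $u\mapsto1/u$ are rotations of the octahedron with vertices $0,\infty,\pm1,\pm i$. Hence they preserve the set
\[
\Omega=\begin{cases}
\big\{i^a(1+i)/\sqrt2,\ i^a(\sqrt2\pm1) : a\in\Z\big\}&\text{if }k=\Q(\sqrt{-2}),\\[2pt]
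\big\{i^a(1+i)(\sqrt3\pm1)/2 : a\in\Z\big\}&\text{if }k=\Q(\sqrt{-3}),
\end{cases}
\]
which consists of the midpoints of the edges in the first case and of the centers of the faces in the second. By inspection, every element of $\Omega$ is an algebraic integer of $E$ with $\Nm=-1$. In particular $\Omega\subset\BO_E^\times$.

\subsection{Nets}
To a function $\psi:\Z^2\to\BO_E^\times$ we attach the ratios
\begin{align*}
u(m,n)&=\frac{\psi(m+1,n)}{\psi(m,n+1)},& v(m,n)&=\frac{\psi(m+1,n+1)}{\psi(m,n)},\\
\rho(m,n)&=\frac{\psi(m+1,n)}{\psi(m-1,n)},& \sigma(m,n)&=\frac{\psi(m,n+1)}{\psi(m,n-1)}.
\end{align*}
They are related by
\begin{equation}\label{eq:rho}
\rho(m,n)=u(m,n)\,v(m-1,n),\qquad \sigma(m,n)=v(m,n-1)/u(m,n).
\end{equation}
We call $\psi$ a \emph{net} if, at every point $(m,n)$,
\begin{itemize}
\item[(N1)] $u\in\Omega$ and $v=f(u)$;
\item[(N2)] $\Nm\psi(m,n)=(-1)^n$;
\item[(N3)] $\rho\ne-1$ and $\sigma\neq-1$.
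\end{itemize}
The relation $v=f(u)$ is Hirota's equation.

Nets exist. Take $u\in\Omega$ not purely imaginary, put $v=f(u)$, and set
\begin{equation}\label{eq:seed}
\psi_0(m,n)=v^{\lfloor (m+n)/2\rfloor}\,u^{\lfloor (m-n)/2\rfloor}.
\end{equation}
Then (N1) and (N2) are clear. Condition (N3) holds because $uv=-1$ and $v=-u$ amount to $u^2\mp2iu+1=0$, and the roots of these equations are purely imaginary.

\subsection{The subdivision rule}
Given a net $\psi$, define $\psi'=R\psi$ by
\begin{align*}
\psi'(2m,2n)&=(-1)^m\,i^{(m+n)^2},\\
\psi'(2m+1,2n)&=i(-1)^n\,\psi(m,n)\,\psi(m+1,n),\\
\psi'(2m,2n+1)&=(-1)^m\,\psi(m,n)\,\psi(m,n+1),\\
\psi'(2m+1,2n+1)&=\psi'(2m,2n)\,f\big(i(-1)^{m+n}u(m,n)\big).
\end{align*}
The ratios of $\psi'$ are denoted by $u',v',\rho',\sigma'$.

\begin{Prop}\label{Prop:R}
The function $R\psi$ is a net. If $u$ is doubly periodic, then so is $u'$. Moreover,
\begin{equation}\label{eq:fold}
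\begin{aligned}
\rho'(2m,2n)&=\rho(m,n),&\qquad \rho'(2m+1,2n)&=-i(-1)^{m+n},\\
\sigma'(2m,2n)&=\sigma(m,n),& \sigma'(2m,2n+1)&=i(-1)^{m+n}.
\end{aligned}
\end{equation}
\end{Prop}

\begin{proof}
The values of $\psi'$ are units and satisfy (N2), because $\Nm(i)=1$ and $\Nm=-1$ on $\Omega$.

Fix $(m,n)$. Let $a,b,c,d$ be the values of $\psi$ at $(m,n)$, $(m+1,n)$, $(m,n+1)$, $(m+1,n+1)$, so that $u=b/c$ and $v=d/a$. Put
\[
C=\psi'(2m,2n),\qquad h=i(-1)^n,\qquad \kappa=(-1)^m,\qquad j=h/\kappa=\pm i .
\]
On the block with lower left corner $(2m,2n)$, with the first coordinate increasing to the right and the second upwards, $\psi'$ takes the values
\[
\begin{array}{ccc}
jC&-h\,cd&-C\\[2pt]
\kappa\,ac&Cf(ju)&-\kappa\,bd\\[2pt]
C&h\,ab&-jC .
\end{array}
\]
By \eqref{eq:f} we have $jf(ju)=f(jv)$. So the pairs $(u',v')$ of the four small squares, in their natural positions, are
\[
\begin{array}{cc}
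\big(-f(jv),\,-jv\big)\quad&\big(-ju,\,-1/f(ju)\big)\\[3pt]
\big(ju,\,f(ju)\big)\quad&\big(1/f(jv),\,jv\big).
\end{array}
\]
In each case $u'\in\Omega$, and $v'=f(u')$ by \eqref{eq:f}. This proves (N1) and the statement about periodicity. The formulas \eqref{eq:fold} are read off from the definition.

It remains to check (N3) at the points not covered by \eqref{eq:fold}. At $(2m+1,2n+1)$ we have $\rho'=-uv$ and $\sigma'=-v/u$. Each of the equations $uf(u)=1$ and $f(u)=u$ gives $u=\pm1$, which is not in $\Omega$. Finally,
\[
\rho'(2m+2,2n+1)=\frac{f\big(-ju(m+1,n)\big)}{f(jv)},\qquad
\sigma'(2m+1,2n+2)=-\frac{f\big(-ju(m,n+1)\big)}{f(jv)} .
\]
Since $-f(jv)=f(j/v)$, the first equals $-1$ only if $u(m+1,n)\,v=-1$. The second equals $-1$ only if $u(m,n+1)=-v$. By \eqref{eq:rho}, both are excluded by (N3) for $\psi$.
\end{proof}

\subsection{The space of nets}
Let $U=\{z\in\BO_E^\times:\Nm z=1\}$. Fix a torsion-free subgroup $U_0$ of finite index in $U$, and a finite set $W$ of representatives of $U$ modulo the squares of elements of $U_0$.

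We may multiply a net by $c\in U$ at the points with $m+n$ even and by $c'\in U$ at the other points, without changing $u,v,\rho,\sigma$. Call a net \emph{normalized} if $\psi(0,0)=1$ and $\psi(1,0)\in W$. Each net is normalized by exactly one such operation in which $cc'=\varepsilon^{-2}$ for some $\varepsilon\in U_0$, and $\varepsilon$ is unique.

Let $\Nc$ be the set of normalized nets. An element of $\Nc$ is determined by $\psi(1,0)$ and the function $u$, and its value at a given point ranges over a finite set. Thus $\Nc$ is compact in the topology of pointwise convergence. For $P\in\Z^2$ let $P\cdot\psi$ be the normalization of $\psi(\,\cdot+2P)$. This is an action of $\Z^2$ on $\Nc$ by homeomorphisms.

For $J\ge1$, call a net \emph{$J$-folded} if there are even integers $m_0,n_0$ such that, for $1\le l\le J$,
\begin{align*}
\rho(m+2^l,n)&=-\rho(m,n)&&\text{if } m\equiv m_0+2^{l-1}\ (\mathrm{mod}\ 2^l)\text{ and } n\equiv n_0\ (\mathrm{mod}\ 2^J),\\
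\sigma(m,n+2^l)&=-\sigma(m,n)&&\text{if } n\equiv n_0+2^{l-1}\ (\mathrm{mod}\ 2^l)\text{ and } m\equiv m_0\ (\mathrm{mod}\ 2^J).
\end{align*}
Only the classes of $m_0,n_0$ modulo $2^J$ matter, so this is a closed $\Z^2$-invariant condition on $\Nc$. Let $\Nc_\infty$ be the set of normalized nets which are $J$-folded for all $J$.

By \eqref{eq:fold}, every net of the form $R^J\psi$ is $J$-folded, with $m_0=n_0=0$. Let $\psi_J$ be the normalization of $R^J\psi_0$, with $\psi_0$ as in \eqref{eq:seed}. Then every limit point of the sequence $(\psi_J)$ lies in $\Nc_\infty$, so $\Nc_\infty\ne\varnothing$. Each $\psi_J$ has a finite $\Z^2$-orbit, since its function $u$ is doubly periodic.

\begin{Lem}\label{Lem:aperiodic}
Let $\psi\in\Nc_\infty$. As $(m,n)$ ranges over $2\Z^2$, there are infinitely many different sequences $\big(\rho(m+l,n)\big)_{l\ge1}$. The same is true of $\big(\rho(m-l,n)\big)_{l\ge1}$, of $\big(\sigma(m,n+l)\big)_{l\ge1}$ and of $\big(\sigma(m,n-l)\big)_{l\ge1}$.
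\end{Lem}

\begin{proof}
The four cases are alike. Suppose that there are only $Q$ sequences of the first kind. Then, for every even $n$, the function $\rho(\cdot,n)$ is eventually periodic to the right with an even period $p\le2Q$. Choose $J$ with $2^J>2Q$, and take $n=n_0$ from the definition of a $J$-folded net. Then $p$ is an odd multiple of $2^l$ for some $1\le l\le J$. Hence $\rho(m+p,n)=-\rho(m,n)$ for all $m$ in a residue class, a contradiction.
\end{proof}

\section{From nets to bounded orbits}\label{Sec:Orbits}

From now on $K\supset k$ is admissible. Its two places are given by the embeddings $\iota_1,\iota_2:K\to\C$ which are the identity on $k$. We identify $\SL_2(K)$ with its image in $G$, and write $g=(g_1,g_2)$ for elements of $G$.

Let $t$ be as in \eqref{eq:adm}. The product $\iota_1(t)\iota_2(t)$ is a unit of $k$, so it has modulus $1$. As $t$ is not a root of unity, we can number the places so that
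\[
|\iota_1(t)|=\delta<1,\qquad |\iota_2(t)|=\delta^{-1}.
\]
Since $1-t^4=(1-t^2)(1+t^2)$, the unit $t^2$ also satisfies \eqref{eq:adm}. We may therefore assume that $\delta$ is as small as we wish. In this section implied constants do not depend on $t$.

\subsection{An integral cocycle}
Put $s=(1+t)/2$ and $s'=(1-t)/2$. Both lie in $\BO$. By \eqref{eq:adm},
\[
\mu:=\frac{s'}{s}=\frac{1-t^2}{(1+t)^2}=\alpha^2+\beta^2\qquad\text{for some }\alpha,\beta\in K .
\]
For $z=z_1+z_2i\in E$ with $z_1,z_2\in k$, define the following matrices over $K$:
\[
[z]=\begin{pmatrix}z_1&-z_2\\z_2&z_1\end{pmatrix},\qquad
\mathsf J=\begin{pmatrix}\alpha&\beta\\\beta&-\alpha\end{pmatrix},\qquad
L(z)=1+[z]\mathsf J .
\]
Then $\mathsf J^2=\mu$ and $\mathsf J[z]=[z^\tau]\mathsf J$. Consequently
\begin{equation}\label{eq:LL}
L(z)L(w)=1+[z+w]\mathsf J+\mu[zw^\tau],\qquad \det L(z)=1-\mu\Nm z .
\end{equation}

Given a net $\psi$, label the horizontal and the vertical edge starting at $(m,n)$ by
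\[
\Delta_1(m,n)=\psi(m,n)\psi(m+1,n),\qquad \Delta_2(m,n)=i\,\psi(m,n)\psi(m,n+1).
\]
By (N2), $\Nm\Delta_1=1$ and $\Nm\Delta_2=-1$. The ratios of consecutive labels in a row are the numbers $\rho$, and in a column they are the numbers $\sigma$.

\begin{Lem}\label{Lem:Lax}
For every net and all $m,n$,
\[
L\big(\Delta_1(m,n)\big)\,L\big(\Delta_2(m+1,n)\big)=L\big(\Delta_2(m,n)\big)\,L\big(\Delta_1(m,n+1)\big).
\]
\end{Lem}

\begin{proof}
With $a,b,c,d$ as in the proof of Proposition~\ref{Prop:R}, the claim is $L(ab)L(ibd)=L(iac)L(cd)$. We use \eqref{eq:LL}. The equality $ab+ibd=iac+cd$ is equivalent to $d/a=f(b/c)$. Also
\[
ab\,(ibd)^\tau=-\frac{ab}{ibd}=\frac{ia}{d}=\frac{iac}{cd}=iac\,(cd)^\tau. \qedhere
\]
\end{proof}

Let $\Rc$ be the $\BO$-module spanned by the matrices $[z]$ and $[z]s\mathsf J$ with $z\in\BO_E$. Since $(s\mathsf J)^2=ss'\in\BO$, it is an order in $M_2(K)$. So the group $\Gamma'=\Rc\cap\SL_2(K)$ is commensurable with $\Gamma$.

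Let $e_1,e_2$ be the standard basis of $\Z^2$. For $\psi\in\Nc$ let $\varepsilon_r\in U_0$ be the unit used to normalize $\psi(\,\cdot+2e_r)$. Thus the labels of $e_r\cdot\psi$ are the translated labels of $\psi$ multiplied by $\varepsilon_r^{-2}$. Define
\begin{align*}
B_{e_1}(\psi)&=\frac st\,L\big(\Delta_1(0,0)\big)L\big(\Delta_1(1,0)\big)[\varepsilon_1],\\
B_{e_2}(\psi)&=s\,L\big(\Delta_2(0,0)\big)L\big(\Delta_2(0,1)\big)[\varepsilon_2].
\end{align*}
The labels and the units in these formulas range over a finite set which does not depend on $t$.

\begin{Lem}\label{Lem:cocycle}
These matrices lie in $\Gamma'$. They extend to a cocycle $B_P(\psi)\in\Gamma'$, $P\in\Z^2$, that is,
\[
B_{P+P'}(\psi)=B_P(\psi)\,B_{P'}(P\cdot\psi).
\]
\end{Lem}

\begin{proof}
By \eqref{eq:LL}, $sL(z)L(w)=s+[z+w]s\mathsf J+s'[zw^\tau]\in\Rc$ for $z,w\in\BO_E$. Since $t$ is a unit, both matrices are in $\Rc$. Their determinants are $(s-s')^2/t^2=1$ and $(s+s')^2=1$.

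For $\varepsilon\in U$ we have $[\varepsilon]L(\varepsilon^{-2}z)=L(z)[\varepsilon]$. So each of the products $B_{e_1}(\psi)B_{e_2}(e_1\cdot\psi)$ and $B_{e_2}(\psi)B_{e_1}(e_2\cdot\psi)$ has the form $(s^2/t)\,\Pi\,[\varepsilon]$. Here $\varepsilon$ normalizes the translate of $\psi$ by $(2,2)$, and $\Pi$ is the product of the matrices $L$ along a monotone path from $(0,0)$ to $(2,2)$. By Lemma~\ref{Lem:Lax}, $\Pi$ does not depend on the path.
\end{proof}

\subsection{Invariant lines}
For $r=1,2$, pass to a basis of $\C^2$ consisting of eigenvectors of $[i]$, suitably scaled. This gives $h_r\in\SL_2(\C)$ with
\begin{equation}\label{eq:basis}
h_r[z]h_r^{-1}=\begin{pmatrix}z&0\\0&z^\tau\end{pmatrix},\qquad
h_r\,\iota_r\big(L(z)\big)\,h_r^{-1}=\begin{pmatrix}1&z\\ \iota_r(\mu)z^\tau&1\end{pmatrix}.
\end{equation}
In these bases, the horizontal edges at the first place and the vertical edges at the second place have matrices of the form
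\[
M(z)=\begin{pmatrix}1&z\\ \nu/z&1\end{pmatrix},
\]
with $\nu=\iota_1(\mu)$ and $\nu=-\iota_2(\mu)$ respectively. In both cases $0<|1-\nu|\ll\delta$. We let matrices act on $\C\cup\{\infty\}$ by M\"obius maps, so that $\xi$ stands for the line spanned by the column $(\xi,1)$.

Let $\Pc=\{ww':w,w'\in\Omega\}\smallsetminus\{-1\}$. This finite set is closed under inversion. By \eqref{eq:rho} and (N3), it contains all values of $\rho$ and $\sigma$.

\begin{Lem}\label{Lem:lines}
Let $\delta$ be small. To each sequence $(z_m)_{m\in\Z}$ with $z_{m+1}/z_m\in\Pc$ one can assign numbers
\[
\xi_m^+=z_m\big(1+O(\delta)\big),\qquad \xi_m^-=-z_{m-1}\big(1+O(\delta)\big)
\]
such that $M(z_m)\,\xi^\pm_{m+1}=\xi^\pm_m$. The number $\xi_m^+/z_m$ is a continuous injective function, the same for all $m$, of the sequence $(z_{m+l}/z_{m+l-1})_{l\ge1}$. Likewise $\xi^-_m/z_{m-1}$ is such a function of $(z_{m-l}/z_{m-l-1})_{l\ge1}$.
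\end{Lem}

\begin{proof}
If $\rho=z_{m+1}/z_m$, then $M(z_m)$ maps $z_{m+1}\eta$ to $z_m\varphi_\rho(\eta)$, where
\[
\varphi_\rho(\eta)=1+(1-\nu)\frac{\rho\eta}{1+\nu\rho\eta}.
\]
Fix a closed disc about $1$ on which $1+\rho\eta\neq0$ for all $\rho\in\Pc$. On this disc $\varphi_\rho=1+O(\delta)$ and $\varphi_\rho'=O(\delta)$. So, for each sequence $\rho_1,\rho_2,\dots$ in $\Pc$, the limit
\[
\eta=\lim_{l\to\infty}\varphi_{\rho_1}\circ\dots\circ\varphi_{\rho_l}(1)
\]
exists and depends continuously on the sequence. Put $\xi_m^+=z_m\eta$, with $\rho_l=z_{m+l}/z_{m+l-1}$. We have
\[
\frac{\eta-1}{1-\nu}=\frac{\rho_1}{1+\rho_1}+O(\delta).
\]
Hence $\eta$ determines $\rho_1$. Since $\varphi_{\rho_1}$ is injective, it then determines $\rho_2$, and so on.

As $M(z)M(-z)=1-\nu$ is scalar, the numbers $\xi^-_m$ are obtained by applying this construction to the sequence $(-z_{-m-1})_m$.
\end{proof}

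For $\psi\in\Nc$ let $\xi_1^\pm(\psi)$ be the numbers with index $0$ which the lemma assigns to the row $(\Delta_1(m,0))_m$ at the first place. Let $\xi_2^\pm(\psi)$ be those assigned to the column $(\Delta_2(0,n))_n$ at the second place. By (N3), $|\xi_r^+-\xi_r^-|\gg1$. So the matrices
\[
c_r(\psi)=\begin{pmatrix}\xi_r^+&\xi_r^-/(\xi_r^+-\xi_r^-)\\ 1&1/(\xi_r^+-\xi_r^-)\end{pmatrix}\in\SL_2(\C)
\]
are continuous in $\psi$ and have entries $O(1)$. Set
\[
g(\psi)=\big(c_1(\psi)^{-1}h_1,\ c_2(\psi)^{-1}h_2\big)\in G .
\]
The preimages of the two coordinate axes under $g(\psi)_r$ are the lines $h_r^{-1}\xi_r^\pm(\psi)$.

\begin{Lem}\label{Lem:endpoints}
Let $\xi$ be any of the four functions $\xi_r^\pm$.
\begin{itemize}
\item[\rm(i)] The set $\xi(\Nc)$ is a finite union of totally disconnected compact sets.
\item[\rm(ii)] If $\psi\in\Nc_\infty$, then the set $\{\xi(P\cdot\psi):P\in\Z^2\}$ is infinite.
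\end{itemize}
\end{Lem}

\begin{proof}
The labels of the edges at the origin take finitely many values on $\Nc$. Once they are fixed, $\xi$ is a continuous injective function of a one-sided sequence of values of $\rho$ or $\sigma$. This gives (i), and (ii) follows from Lemma~\ref{Lem:aperiodic}.
\end{proof}

\subsection{Boundedness}
Put $\ell=\log(1/\delta)$. For $D=\big(\diag(\lambda_r,\lambda_r^{-1})\big)_{r=1,2}\in T$ write
\[
\chi(D)=(\log|\lambda_1|,\log|\lambda_2|)\in\R^2 .
\]

\begin{Prop}\label{Prop:diag}
There is a cocycle $D_P(\psi)\in T$ such that
\begin{equation}\label{eq:conj}
g(\psi)\,B_P(\psi)=D_P(\psi)\,g(P\cdot\psi)\qquad(\psi\in\Nc,\ P\in\Z^2).
\end{equation}
For a constant $C_0$ which does not depend on $t$,
\begin{equation}\label{eq:steps}
\big\|\chi\big(D_{e_r}(\psi)\big)-\ell e_r\big\|_\infty\le C_0\qquad(\psi\in\Nc,\ r=1,2).
\end{equation}
\end{Prop}

\begin{proof}
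Define $D_P(\psi)\in G$ by \eqref{eq:conj}. It is a cocycle, so it suffices to consider $P=e_1,e_2$. We work at the first place, in the basis \eqref{eq:basis}.

Let $z_m=\Delta_1(m,0)$, and let $\xi_m^\pm$ be given by Lemma~\ref{Lem:lines}. The numbers $\xi_1^\pm(e_1\cdot\psi)$ are those with index $m=2$, multiplied by $\varepsilon_1^{-2}$. The matrix $[\varepsilon_1]$ acts as multiplication by $\varepsilon_1^2$. Hence $B_{e_1}(\psi)$ maps $\xi_1^\pm(e_1\cdot\psi)$ to $\xi_1^\pm(\psi)$, which says that $D_{e_1}(\psi)_1$ is diagonal. Its first entry is
\[
\iota_1\Big(\frac st\Big)\,\varepsilon_1^{-1}\prod_{m=0}^1\Big(1+\nu\,\frac{\xi^+_{m+1}}{z_m}\Big).
\]
By (N3) the two factors of the product have modulus $\asymp1$. So this entry has modulus $\asymp\delta^{-1}$.

It follows that the line $\xi_1^\pm(\psi)$ consists exactly of the vectors $w$ with $B_{me_1}(\psi)^{-1}w\to0$ as $m\to\pm\infty$. The cocycle identity gives
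\[
B_{me_1}(\psi)^{-1}B_{e_2}(\psi)=B_{e_2}(me_1\cdot\psi)\,B_{me_1}(e_2\cdot\psi)^{-1},
\]
and $B_{e_2}$ takes finitely many values. Therefore $B_{e_2}(\psi)$ maps $\xi_1^\pm(e_2\cdot\psi)$ to $\xi_1^\pm(\psi)$, and $D_{e_2}(\psi)_1$ is diagonal too. Its entries are $O(1)$, because $\iota_1(s)$, $\iota_1(\mu)$ and the entries of $c_1$ are $O(1)$. As its determinant is $1$, its diagonal entries have modulus $\asymp1$.

At the second place $|\iota_2(s)|\asymp\delta^{-1}$, while $\iota_2(s/t)$ and $\iota_2(\mu)$ are $O(1)$. The same argument applies there, with $e_1$ and $e_2$ interchanged.
\end{proof}

We now fix $t$ so that all of the above holds and $\ell>2C_0$. Put
\[
Z=T\,g(\Nc)\,\Gamma'\Gamma/\Gamma,\qquad Z_\infty=T\,g(\Nc_\infty)\,\Gamma'\Gamma/\Gamma .
\]

\begin{Prop}\label{Prop:compact}
The $T$-invariant sets $Z$ and $Z_\infty$ are compact. If $\psi\in\Nc$ has a finite $\Z^2$-orbit, then the $T$-orbit of $g(\psi)\Gamma$ is compact.
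\end{Prop}

\begin{proof}
Let $T_0=\{D\in T:\|\chi(D)\|_\infty\le\ell\}$, a compact set. We claim that, for each $\psi\in\Nc$,
\begin{equation}\label{eq:cover}
T=\bigcup_{P\in\Z^2}T_0\,D_P(\psi)^{-1}.
\end{equation}
Let $y\in\R^2$. Suppose that the $r$-th coordinate of $y-\chi(D_P(\psi))$ exceeds $\ell$ in absolute value. By \eqref{eq:steps}, replacing $P$ by one of $P\pm e_r$ lowers the $1$-norm of this vector by at least $\ell-2C_0$. After finitely many such steps we reach $P$ with $\|y-\chi(D_P(\psi))\|_\infty\le\ell$. This proves \eqref{eq:cover}.

By \eqref{eq:conj}, $D_P(\psi)^{-1}g(\psi)\Gamma'=g(P\cdot\psi)\Gamma'$. Hence $Z=T_0\,g(\Nc)\,\Gamma'\Gamma/\Gamma$, which is compact since $\Gamma'\Gamma/\Gamma$ is finite. The same holds for $Z_\infty$.

If $\psi$ has a finite orbit, then $P\mapsto B_P(\psi)$ is a homomorphism on its stabilizer, and it takes values in $\Gamma$ on a subgroup of finite index in $\Z^2$. The corresponding elements $D_P(\psi)$ fix $g(\psi)\Gamma$. By \eqref{eq:cover} they form a cocompact subgroup of $T$.
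\end{proof}

\section{Proof of Theorem~\ref{Thm:Main}}\label{Sec:Proof}

The next lemma converts the aperiodicity of folded nets into a restriction on closed orbits.

\begin{Lem}\label{Lem:F}
Let $y\in Z_\infty$, and let $F\supseteq A$ be a closed connected subgroup of $G$ such that $Fy$ is closed. Then either $F=G$, or $K$ is a CM field and $F=F_1\times F_2$ with each $F_r$ conjugate to $\SL_2(\R)$.
\end{Lem}

\begin{proof}
Write $y=g\Gamma$, where $g=D\,g(\psi)\gamma$ with $D\in T$, $\psi\in\Nc_\infty$ and $\gamma\in\Gamma'$. Put $D_P=D_P(\psi)$ and $\gamma_P=\gamma^{-1}B_P(\psi)\in\Gamma'$. Then
\begin{equation}\label{eq:gP}
g\,\gamma_P=D_P\,D\,g(P\cdot\psi).
\end{equation}
Let $\Theta=\Gamma\cap g^{-1}Fg$.

\smallskip
\emph{Step 1: the elements $\gamma_P$ lie in finitely many cosets $\Theta\phi$.}
Choose $a_P\in A$ with $\chi(a_PD_P)=0$. By \eqref{eq:gP}, the elements $a_Pg\gamma_P$ are bounded. Since $Fy$ is closed, it is homeomorphic to $F/g\Theta g^{-1}$, and the points $a_Py$ lie in its compact subset $Fy\cap Z$. Hence $a_P=f_P\,g\theta_Pg^{-1}$, with $f_P\in F$ bounded and $\theta_P\in\Theta$. So the elements $\theta_P\gamma_P$ are bounded. They belong to $\Gamma\Gamma'$, a finite union of cosets of $\Gamma$, and therefore form a finite set.

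\smallskip
\emph{Step 2: neither projection of $F$ to $\SL_2(\C)$ is upper or lower triangular.}
Otherwise, for some $r$, the group $\Theta$ fixes at the $r$-th place the preimage $\mathcal L$ of a coordinate axis under $g_r$. By Step 1, there are then only finitely many lines $\iota_r(\gamma_P)^{-1}\mathcal L$. By \eqref{eq:gP}, these are the lines $h_r^{-1}\xi_r^\pm(P\cdot\psi)$, for one choice of the sign. This contradicts Lemma~\ref{Lem:endpoints}(ii).

\smallskip
\emph{Step 3: the structure of $F$.}
Let $\mathfrak f$ be the Lie algebra of $F$, and let $\mathfrak g_1,\mathfrak g_2$ be those of the factors of $G$. The algebra $\mathfrak f$ is the sum of its intersections with the weight spaces of $A$. The four root spaces have distinct non-zero weights, and by Step 2 each of them meets $\mathfrak f$ non-trivially. So the real subalgebra $\mathfrak f\cap\mathfrak g_r$ spans $\mathfrak g_r$ over $\C$. It is therefore either $\mathfrak g_r$ or a real form of it. Such a real form contains a non-zero nilpotent element, so it is conjugate to $\mathfrak{sl}_2(\R)$.

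The projection of $\Gamma$ to either factor is dense, because $\iota_r(\BO)$ is dense in $\C$. So if $F$ contains a factor of $G$, then $Fy=X_K$ and $F=G$. Otherwise both algebras $\mathfrak f\cap\mathfrak g_r$ are real forms. They are ideals of $\mathfrak f$, and each is its own normalizer in $\mathfrak g_r$. Hence $F=F_1\times F_2$ as in the statement.

\smallskip
\emph{Step 4: in the latter case $K$ is a CM field.}
The trace of every element of $\Theta$ is then real at both places. If $K$ is not CM, its only totally real subfield is $\Q$. Thus
\begin{equation}\label{eq:traces}
\iota_1(\tr\theta)=\iota_2(\tr\theta)\qquad\text{for all }\theta\in\Theta .
\end{equation}
By Step 1 and compactness, there are $P=me_1$ and $P'=(m+n)e_1$, with $n$ arbitrarily large, such that $\theta=\gamma_{P'}\gamma_P^{-1}$ lies in $\Theta$ and $b=g(P'\cdot\psi)g(P\cdot\psi)^{-1}$ is as close to the identity as we like. By \eqref{eq:gP}, $\theta$ is conjugate in $G$ to $D_P^{-1}D_{P'}\,b$. So \eqref{eq:steps} gives
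\[
|\iota_1(\tr\theta)|\ge\tfrac13e^{(\ell-C_0)n},\qquad |\iota_2(\tr\theta)|\le3e^{C_0n}.
\]
Since $\ell>2C_0$, this contradicts \eqref{eq:traces}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
The compact set is $Z$. It contains the $T$-orbits of the points $g(\psi_J)\Gamma$, which are compact by Proposition~\ref{Prop:compact}. If only finitely many of them were distinct, their union would be closed, so one of them would contain a point of $Z_\infty$. This contradicts Lemma~\ref{Lem:F} with $F=T$.

Let $Y$ be any $A$-minimal subset of the non-empty compact set $Z_\infty$. Part (ii) is immediate from Lemma~\ref{Lem:F}.

For (i), suppose that $Y$ is homogeneous. Then the stabilizer of $Y$ in $G$ is a closed subgroup which contains $A$ and acts transitively on $Y$. The orbits of its identity component $F$ are open and closed in $Y$. By Lemma~\ref{Lem:F}, $F$ contains a conjugate of $\SL_2(\R)$ in the first factor. So the set of lines
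\[
\big\{g_1^{-1}(\C\times\{0\}) : g\in G,\ g\Gamma\in Y\big\}
\]
contains an arc. But this set is covered by countably many M\"obius images of $\xi_1^+(\Nc)$. By Lemma~\ref{Lem:endpoints}(i) and Baire's theorem, that is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Measure}]
Let $K$ be one of the infinitely many admissible non-CM fields given by Proposition~\ref{Prop:fields}. No point of $Y$ has a rank one factor. Indeed, the group $F$ in the definition would be $G$, by Theorem~\ref{Thm:Main}(ii). A quotient of $G$ in which the image of $A$ is one-dimensional is a simple factor, possibly modulo its center. There the image of a conjugate of $\Gamma$ is countable and dense, hence not closed.

Every $A$-orbit in $Y$ has closure $Y$, so (a) fails. Since $A$ is abelian and $Y$ is compact, $Y$ carries an $A$-invariant ergodic probability measure. By minimality its support is $Y$. So it is not homogeneous, and (b) fails.
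\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Numbers}]
Let $\psi\in\Nc$, and let $l_r,l_r'$ be the linear forms given by the first and second rows of $g(\psi)_r$. By \cite[Proposition 2.5]{EGL}, the height $\prod_r\|w_r\|_\infty^2$ of non-zero vectors $w$ is bounded below on the lattices $g\,\iota_S(\BO)^2$ with $g\Gamma$ in a compact set. Apply this along the $A$-orbit of $g(\psi)\Gamma$ and take the infimum over $A$. We get $c_0>0$ with
\begin{equation}\label{eq:product}
\prod_{r=1,2}\big|l_r(\iota_rp,\iota_rq)\;l'_r(\iota_rp,\iota_rq)\big|\ge c_0\qquad\text{for all }(p,q)\in\BO^2\smallsetminus\{0\}.
\end{equation}
In particular none of the four forms vanishes at $(1,0)$. So $l_r$ and $l'_r$ are proportional to $p+x_rq$ and $p+x_r'q$ for some $x_r,x_r'\in\C$. Put $\x=(x_1,x_2)$.

We have $\left(\begin{smallmatrix}1&\x\\0&1\end{smallmatrix}\right)=b\,g(\psi)$ with $b$ lower triangular, and $a_{\mathbf t}ba_{\mathbf t}^{-1}$ is bounded for $t_1,t_2\ge0$. Hence $\x$ is totally badly approximable. If $|x_r+\iota_r(p/q)|\le1$ for $r=1,2$, then the numbers $|x'_r+\iota_r(p/q)|$ are bounded, and squaring \eqref{eq:product} gives \eqref{eq:total}.

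Finally, $x_r$ is the image of $\xi_r^-(\psi)$ under a fixed M\"obius map. Let $\mathcal M\subseteq\Nc_\infty$ be a minimal set for $\Z^2$. Suppose that $\xi_r^-$ is constant on a non-empty open subset of $\mathcal M$. Finitely many translates of this subset cover $\mathcal M$, and each $B_P$ takes finitely many values. So $\xi_r^-(\mathcal M)$ is finite by \eqref{eq:conj}, contrary to Lemma~\ref{Lem:endpoints}(ii). Thus the fibers of $\xi_1^-$ and $\xi_2^-$ are nowhere dense in $\mathcal M$. By Baire's theorem, we can choose $\psi\in\mathcal M$ so that $x_1$ and $x_2$ avoid any given countable set. This yields uncountably many $\x$ with transcendental coordinates.
\end{proof}

\appendix

\section{Admissible fields}\label{App}

In a number field containing $i$ every element is a sum of two squares, and some power of any unit is congruent to $1$ modulo $2$. So $\Q(\zeta_8)$ and $\Q(\zeta_{12})$ are admissible. Here is an infinite family.

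\begin{Prop}\label{Prop:fields}
Let $k=\Q(\sqrt{-2})$, and let $w\in\Z[\sqrt{-2}]$ be non-zero and divisible by $\sqrt{-2}$. Then $K=k(\sqrt{w^4+1})$ is admissible. Infinitely many of these fields are not CM.
\end{Prop}

\begin{proof}
Let $t=w^2+\sqrt{w^4+1}$, so that $t^2-2w^2t-1=0$. Then $t$ is a unit. It has infinite order, since $|t-t^{-1}|=2|w|^2\ge4$. In particular $t\notin k$, so $K$ is quartic. The number $(t-1)/2$ is a root of $X^2+(1-w^2)X-w^2/2$, so $t\equiv1\pmod{2\BO}$.

The non-zero sums of two squares in $K$ form a group. It contains $-1=1^2+(\sqrt{-2})^2$, the numbers $w^2$ and $w^2+1$, and
\[
(t+1)^2+(\sqrt{-2})^2=2t\,(w^2+1).
\]
So it contains $1-t^2=-2tw^2$, and $K$ is admissible.

Let $p\equiv1\pmod 8$ be a prime. It splits in $k$ as $\mathfrak p\bar{\mathfrak p}$, and $X^4+1$ has a simple root modulo $\mathfrak p$. By the Chinese remainder theorem there is $w$ divisible by $\sqrt{-2}\,\bar{\mathfrak p}$ with $\operatorname{ord}_{\mathfrak p}(w^4+1)=1$. Then $K/k$ is ramified at $\mathfrak p$ but not at $\bar{\mathfrak p}$, so $K$ is not Galois over $\Q$. A quartic CM field containing $k$ is biquadratic, hence $K$ is not CM. Since $p$ ramifies in $K$, we get infinitely many fields as $p$ varies.
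\end{proof}

For instance, $w=2+\sqrt{-2}$ gives $w^4+1=-27+16\sqrt{-2}$, which has norm $17\cdot73$. So the field named in the introduction is admissible and not CM.

\end{document}
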